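# Almost all prime knots are chiral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that among the prime knots with at most $n$ crossings, the proportion which are achiral or invertible tends to zero exponentially. The proof rests on a pattern theorem for knot types, as opposed to knot diagrams: any given prime tangle occurs linearly many times in all but an exponentially small proportion of prime knots. One consequence is that hyperbolic knots are exponentially rare. We also show that the number of prime knots has an exponential growth rate.

## §1. Introduction

Whether a knot differs from its mirror image is one of the oldest questions in knot theory. Following Jiang, Lin, Wang and Wu [JLWW], we call an oriented knot $K$ *$\epsilon$-achiral*, where $\epsilon=\pm1$, if an orientation-reversing homeomorphism of $S^3$ carries $K$ to $\epsilon K$. It is *absolutely chiral* if this happens for neither sign. It is *invertible* if an orientation-preserving homeomorphism carries $K$ to $-K$. We call $K$ *symmetric* if it is $(+1)$-achiral, $(-1)$-achiral or invertible.

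The aim of [JLWW] was to find general theorems on chirality, and the torus decomposition was used there to show that whole families of satellites are absolutely chiral. Those results, later obstructions such as [Co] and [Ju], and the knot tables all suggest that symmetry is exceptional. It is often said that almost all knots are chiral, and that almost all are non-invertible. Let $\mathcal P_n$ be the set of prime knots with crossing number at most $n$, and put $p_n=|\mathcal P_n|$. As far as we know, neither statement has been proved for $\mathcal P_n$. The closest results are the following.

(1) The number $p_n$ lies between two exponential functions of $n$ [ES], [W].

(2) Achiral knots are exponentially rare among two-bridge knots [ES]. Alternating links can be counted through their diagrams [ST], but they are themselves exponentially rare [Th].

(3) Almost all knot *diagrams* contain any given pattern and have no symmetry as planar maps [Ch].

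(4) The proportion of satellites in $\mathcal P_n$ does not tend to $0$. This was proved by Belousov and Malyutin [BM], following [M], by tying a knot in two strands of a diagram.

Results on diagrams do not pass to knots. A knot may have very many diagrams with at most $n$ crossings, and neither its symmetries nor its tangle decompositions need be visible in them.

We will see that there is an $\eta>0$ such that
$$\#\{K\in\mathcal P_n : K \text{ is symmetric}\}\le e^{-\eta n}\,p_n$$
for all large $n$ (Theorem 6.1). So almost all prime knots are absolutely chiral and non-invertible.

The other purpose of this paper is to describe a typical prime knot. We show that $\lim p_n^{1/n}$ exists (Theorem 3.2). We also show that, with exponentially rare exceptions, a knot in $\mathcal P_n$ contains linearly many copies of any given prime tangle (Theorem 5.3 and Corollary 5.4). In particular the proportion of satellites in $\mathcal P_n$ tends to $1$, and that of hyperbolic knots tends to $0$ exponentially. No conjecture on the behavior of the crossing number is assumed.

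In Section 2 we construct a tangle whose copies in a prime knot, called marks, are canonical. In Section 3 we use marks to encode spatial graphs by prime knots. Sections 4 and 5 contain the proof of the pattern theorem. The scheme is Kesten's [Ke]: if many knots had few marks, then inserting marks at a sparse set of places would produce too many knots. The difficulty is to show that different places give different knots. We insert marks all along a short closed curve in the diagram, so that the new knot remembers the tangle enclosed by the curve. If a diagram had few distinct tangles of this kind, a dictionary compression in the manner of [ZL] would give a short description of the knot group, and few knots have one. In Section 6 we deduce asymmetry from the pattern theorem, an idea used for planar maps by Richmond and Wormald [RW].

*Notations and conventions.* We work in the PL category. Knots are counted up to isotopy and without orientation; other conventions change the counts by bounded factors. Prime knots are nontrivial, and $c(K)$ is the crossing number. A set of prime knots is *exponentially rare* if, for some $\eta>0$ and all large $n$, it has at most $e^{-\eta n}p_n$ members in $\mathcal P_n$. The letter $A$ denotes a constant which depends only on the tangle $T$ of Section 2, and which may increase from one occurrence to the next.

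A *trivial ball* for $K$ is a ball meeting $K$ in one unknotted arc. If $K$ is prime, every sphere meeting $K$ transversely in two points bounds a trivial ball.

Diagrams are drawn on a sphere $S^2$, which divides $S^3$ into an upper and a lower ball. The knot lies in $S^2$ except near the crossings. Each edge of an oriented diagram has a Wirtinger generator, based in the upper ball. A crossing is *active* if the generators of its four edges are not all equal.

The group of a nontrivial knot is not cyclic, while the complement of $K$ in a trivial ball has infinite cyclic group. This gives the following facts, which we use throughout.

**Lemma 1.1.** *Every diagram of a nontrivial knot has an active crossing. Coherently oriented meridians which lie in a trivial ball, together with their paths to a common base point, are equal in the knot group.*

## §2. Marks in prime knots

A *tangle* is a 3-ball with two disjoint proper arcs, its *strings*. It is *prime* if it is not rational and no ball meets the strings in a single knotted arc. We regard a knot or tangle as the singular locus of an orbifold with cone angle $\pi$, and we use "incompressible" in the orbifold sense. We need the following standard facts; see [Li], [BS] and [BMP].

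(a) A nontrivial knot is prime if and only if its orbifold is irreducible. A tangle is prime if and only if its orbifold is irreducible with incompressible boundary. Irreducibility is preserved by cutting along incompressible surfaces and by gluing along incompressible boundary components. The gluing surfaces remain incompressible.

(b) The orbifold of a prime knot or tangle has a *characteristic family*. This is a minimal family of disjoint incompressible tori and Conway spheres which cuts it into Seifert fibred and atoroidal pieces. It is unique up to isotopy.

It follows from (b) that disjoint finite-volume hyperbolic suborbifolds with incompressible boundary are simultaneously isotopic to pieces, up to collars. Indeed, add the characteristic family of their complement to their boundaries, and discard the superfluous members.

Let $H$ be the quotient of the exterior of the hyperbolic chain link $6^3_1$ by its strong inversion. It is a hyperbolic orbifold whose underlying space is $S^3$ with three open balls removed. Its singular locus consists of six arcs, with four ends on each boundary sphere. Shrinking the spheres to points gives a 4-valent graph, which is connected because the arcs come from a single axis. Fix an Euler circuit of this graph.

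Let $Q$ be the sum of two rational tangles $1/3$. This is a prime tangle with unknotted strings. Given a prime tangle $P$, glue $P$ and $Q$ to two boundary spheres of $H$ so that their strings follow the Euler circuit. The result is a tangle $T=T(P)$. By (a) and (b) it is prime, and $H$ is the piece adjacent to its boundary.

**Lemma 2.1.** *(1) $T$ is not contained in the unknot.*

*(2) The strings of $T$ are not parallel.*

*(3) The homeomorphisms of $T$ induce only finitely many isotopy classes of maps of its four-punctured boundary sphere.*

*Proof.* (1) This is Krebes's example [Kr]. The double branched cover of $Q$ is Seifert fibred over a disc and has first homology $\mathbb Z\oplus\mathbb Z_3$. A compact 3-dimensional submanifold of $S^3$ has torsion-free first homology. So $Q$ is not contained in the unknot.

(2) The double branched cover of two parallel strings is a solid torus or the exterior of a composite knot. Neither has a hyperbolic piece adjacent to its boundary.

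(3) A homeomorphism of $T$ can be isotoped to preserve $H$. Now apply Mostow–Prasad rigidity. $\square$

A *mark* in a knot $K$ is a ball $B$ such that $(B,B\cap K)$ is homeomorphic to $T$. It is *positive* if the homeomorphism can be chosen to preserve orientation. Let $j(K)$ be the largest number of disjoint positive marks in $K$.

**Lemma 2.2.** *There is an integer $j_0\ge3$ with the following property. Suppose a prime knot $K$ has $j_0$ disjoint marks. Then it has a family $\mathcal M(K)$ of at most $A\,c(K)$ disjoint marks with incompressible boundaries, such that every family of three or more disjoint marks is carried onto a subfamily of $\mathcal M(K)$ by an isotopy of $(S^3,K)$.*

*Proof.* Take three or more disjoint marks, and let $B$ be one of them. The tangle outside $B$ has no local knot, since otherwise $B$ would lie in a trivial ball, contrary to Lemma 2.1(1). It is not rational, since it contains another mark and every rational tangle lies in the unknot. Hence it is prime, and $\partial B$ is incompressible.

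Apply (b) to the copies of $H$ in these marks. After an isotopy the marks are bounded by members of the characteristic family $\mathcal F$ of $K$. These members are distinct, since the space between two of the marks contains a third one and so is not a product.

Let $\mathcal M(K)$ consist of all marks bounded by members of $\mathcal F$. Each contains in its interior exactly $f$ members of $\mathcal F$, where $f$ is the size of the characteristic family of $T$. So no two are nested. If two of them cover $S^3$, then $|\mathcal F|\le 2f+2$, which is impossible if we take $j_0=2f+3$. Hence they are disjoint.

Their boundaries lift to disjoint, non-parallel incompressible tori in the double branched cover of $K$. That cover has a triangulation with $O(c(K))$ tetrahedra, so Haken's finiteness theorem gives the bound. $\square$

Thus $j(K)\le A\,c(K)$ for all prime knots. In the situation of the lemma, every homeomorphism of $(S^3,K)$ can be isotoped to preserve $\mathcal M(K)$.

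The next lemma is needed only in Section 6.

**Lemma 2.3.** *There is a prime tangle $P_0$ such that every homeomorphism of $T(P_0)$ preserves the orientation of the ball, and sends one of the strings to itself preserving its direction.*

*Proof.* Let $J$ be the $(3,5,7)$ pretzel knot. It is prime and has nonzero signature, and it is not invertible [Tr]. So it is not symmetric. Choose an unknotted circle $U$ in $S^3-J$ representing a nontrivial element of the commutator subgroup. Remove from $S^3$ a ball which meets $J\cup U$ in a trivial tangle with one arc from each component. Let $P_0$ be the remaining tangle.

One string of $P_0$ is knotted like $J$ and the other is unknotted, so $P_0$ is not rational. A local knot of $P_0$ would lie on $J$, and the complementary ball would be a trivial ball for $J$ containing $U$. As $U$ has linking number zero with $J$, it would be null-homotopic. So $P_0$ is prime.

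A homeomorphism of $T(P_0)$ can be isotoped to preserve $H$. It then preserves $P_0$, because the strings of $Q$ are unknotted, and it preserves the knotted string of $P_0$. Since $J$ is not symmetric, it preserves the orientation of the ball and the direction of this string. $\square$

## §3. Webs and the growth rate

The *cross* is the part of the $x$-axis and the $y$-axis lying in the unit ball. A *web* is a connected 4-valent graph $\Gamma\subset S^3$ together with disjoint balls about its vertices. Each of these is identified with the unit ball by an orientation-preserving homeomorphism taking $\Gamma$ to the cross. An *equivalence* of webs is an orientation-preserving homeomorphism of $S^3$ which respects the graphs and these identifications. In a diagram of a web the crosses lie in $S^2$ and the $z$-axes point upward.

A web is *prime* if every sphere which avoids the vertex balls and meets $\Gamma$ transversely in two points bounds a ball meeting $\Gamma$ in an unknotted arc.

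**Lemma 3.1.** *Let $\Gamma$ be a prime web with $v\ge j_0$ vertices which has a diagram with $n$ crossings. One can replace the crosses by positive marks so as to obtain a prime knot $\hat\Gamma$ with $c(\hat\Gamma)\le n+Av$. A given knot $K'$ arises in this way from at most $\binom{j(K')}{v}A^v$ inequivalent webs with $v$ vertices.*

*Proof.* Fix two positive copies of $T$ in the unit ball which have the same endpoints as the cross and join them in different ways. Insert one of the two at each vertex, so as to minimize the number of components. If there were several components, some vertex ball would meet two of them, since $\Gamma$ is connected. Changing the choice at that vertex would merge them. So we obtain a knot, with at most $n+Av$ crossings.

The orbifold outside the vertex balls is irreducible, because $\Gamma$ is connected and prime. Suppose one of its boundary spheres is compressible. By parity the compressing disc misses $\Gamma$. Compression gives two spheres, each meeting $\Gamma$ twice, with the vertex between them. Each bounds a trivial ball on the side away from that vertex. Then $\Gamma$ has only one vertex, a contradiction. By (a), $\hat\Gamma$ is prime.

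By Lemma 2.2 the vertex balls are isotopic to $v$ of the $j(K')$ positive members of $\mathcal M(K')$. To recover the web we must choose these members, and for each one say how the cross is attached to its boundary. By Lemma 2.1(3) there are boundedly many ways to do this at each vertex. $\square$

**Theorem 3.2.** *The limit $\mu=\lim_{n\to\infty}p_n^{1/n}$ exists, and $1<\mu<\infty$.*

*Proof.* Take any sequence $K_1,\dots,K_t$ in $\mathcal P_n$, with $t$ large. Draw diagrams of these knots side by side, each with at most $n$ crossings and with an active crossing $c_i$ on the outer face. Join small discs about the $c_i$ by bands in the outer face to form a single disc. Let $C$ be its boundary, and let $C'$ be a parallel copy of $C$. The union $\Gamma$ of the curves $K_1,\dots,K_t,C,C'$ is a web with $8t$ vertices. We place the $x$-axes along the $K_i$.

This web is prime. A sphere meeting $\Gamma$ in two points meets just one of the curves. The other curves form a connected set, which lies on one side, so the other side contains only an arc. If this is an arc of $C$ or $C'$, it is unknotted. If it is a knotted arc of $K_i$, then the first side is a trivial ball for $K_i$ containing $C$. Following $C$ around $c_i$, we see from Lemma 1.1 that $c_i$ is not active, a contradiction.

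The web determines the sequence up to rotation and reversal. The knot $\hat\Gamma$ has at most $t(n+A)$ crossings, so $j(\hat\Gamma)\le Atn$. Since $\binom{Atn}{8t}\le(An)^{8t}$, Lemma 3.1 gives
$$p_n^{\,t}\le 2t\,(An)^{8t}\,p_{t(n+A)}.$$
Let $t\to\infty$. As $p_k$ is nondecreasing,
$$\liminf_{k\to\infty}\frac{\log p_k}{k}\ \ge\ \frac{\log p_n-8\log(An)}{n+A}.$$
Taking the upper limit in $n$ shows that the limit exists. It is greater than $1$ by [ES] and finite by [W]. $\square$

## §4. Circles in a diagram

In this section $K$ is an oriented prime knot with a diagram $D$, and $c_0$ is a fixed active crossing. A *circle* is a simple closed curve in $S^2$ which meets $D$, and does so transversely and away from the crossings.

A circle $C$ bounds a disc $S_C^+$ in the upper ball and a disc $S_C^-$ in the lower ball, both with interior disjoint from $K$. Together they form a sphere $S_C$. For disjoint circles we choose disjoint spheres. The *inside* of $C$ is the side not containing $c_0$, and $B_C$ is the corresponding ball bounded by $S_C$.

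Let $\mathcal C$ be a finite family of disjoint circles. Its union with $K$ is a web $\Gamma(\mathcal C)$. At each vertex we let the $x$-axis run along $K$ towards the inside, and we let the sphere be the plane $x=0$. Denote by $j(K,\mathcal C)$ the largest number of disjoint positive marks of $K$ which avoid all the spheres $S_C$, $C\in\mathcal C$.

A circle is *idle* if it lies in the interior of a trivial ball.

**Lemma 4.1.** *Let $B$ be a trivial ball whose boundary avoids the circles of $\mathcal C$. Then an isotopy fixing $\Gamma(\mathcal C)$ moves $\partial B$ off their spheres.*

*In particular, if $C$ is idle then $B_C$ lies in a trivial ball. Every circle inside $C$ is then idle, and all edges meeting the inside of $C$ have the same generator.*

*Proof.* A curve of $\partial B\cap S_C^\pm$ has linking number zero with $K$. So it does not separate the two points of $K$ on $\partial B$, and it bounds discs missing the graph both in $\partial B$ and in $S_C^\pm$. The graph is connected, so its complement is irreducible. We can therefore remove these curves, starting with one that is innermost on $\partial B$.

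If $C\subset B$, it follows that one of the two balls bounded by $S_C$ lies in a trivial ball. By Lemma 1.1 it is not the one containing $c_0$. The last assertion also follows from Lemma 1.1. $\square$

**Lemma 4.2.** *Every family $\mathcal C$ has a subfamily $\mathcal C'$ with the following properties.*

*(1) $\mathcal C'$ contains all members of $\mathcal C$ which are not idle.*

*(2) $j(K,\mathcal C')=j(K,\mathcal C)$.*

*(3) If $\mathcal S$ is a family of non-idle circles, disjoint from each other and from those of $\mathcal C'$, then $\Gamma(\mathcal C'\cup\mathcal S)$ is prime.*

*Proof.* Suppose some trivial ball $B$ has boundary disjoint from the circles of the family and contains some of them. Delete those circles, and repeat as long as possible. Let $\mathcal C'$ be what remains. Then (1) is clear.

For (2), consider one step. By Lemma 4.1 we may assume that the deleted spheres lie in $B$ and the remaining spheres lie outside it. Take disjoint marks which avoid the remaining spheres. The arc $K\cap B$ lies in a component of the part of $K$ off the remaining spheres. Choose a point of that component outside the marks, and a small trivial ball $B_0$ about it. Both $B_0$ and $B$ are regular neighborhoods of subarcs of this component. So an isotopy of $(S^3,K)$ fixing the remaining spheres takes $B_0$ to $B$. It moves the marks off $B$, and hence off the deleted spheres.

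For (3), take a sphere meeting the web in two points. By parity both lie on $K$ or both lie on one circle. If they lie on a circle, the side away from $K$ contains only an arc of that circle, which is unknotted. If they lie on $K$, the sphere bounds a trivial ball for $K$. This ball contains no member of $\mathcal S$, and by construction no member of $\mathcal C'$. $\square$

**Lemma 4.3.** *If $\Gamma=\Gamma(\mathcal C)$ is prime and has $v\ge j_0$ vertices, then $j(\hat\Gamma)\le v+j(K,\mathcal C)$.*

*Proof.* We may assume that the vertex balls belong to $\mathcal M(\hat\Gamma)$. Consider the other positive members. Their boundaries are incompressible, and the complement of $\Gamma$ is irreducible. So we can remove all closed curves in which these boundaries meet the discs $S_C^\pm$.

Suppose such a mark $B$ has a string on a circle $C$. The component of $B\cap S_C^+$ along this string is either a disc joining the string to $\partial B$, or a rectangle joining the two strings. In the first case $T$ has compressible boundary. In the second its strings are parallel. Both are impossible.

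So these marks miss all the circles, and hence all the spheres. They are therefore marks of $K$ counted by $j(K,\mathcal C)$. $\square$

Two circles $C,C'$ are *alike* if there is a homeomorphism $f$ of $(S^3,K)$, preserving both orientations, with $f(B_C)=B_{C'}$ and $f(S_C^\pm)=S_{C'}^\pm$. Up to isotopy, the restriction of $f$ to $S_C$ is then determined by a cyclic matching of the points of $C\cap K$ with those of $C'\cap K$. So if we replace the inside of $C'$ by a suitably rotated copy of the inside of $C$, we obtain another diagram of $K$.

**Lemma 4.4.** *Suppose there is an equivalence $f$ from $\Gamma(\{C\})$ to $\Gamma(\{C'\})$ which preserves the orientation of $K$. Then $C$ and $C'$ are alike.*

*Proof.* Let $E$ be the exterior of $\Gamma(\{C'\})$. The discs $f(S_C^+)$ and $S_{C'}^+$ agree in the vertex balls. So their boundary curves on $\partial E$ differ only by twists about the meridians of the edges of $C'$. Both curves are null-homologous in $E$. These meridians are linearly independent in $H_1(E)$, because the graph stays connected when the edges of $C'$ are deleted. Hence there are no twists.

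The boundaries of the lower discs then agree as well, being disjoint from those of the upper discs. In the irreducible manifold $E$, two systems of disjoint discs with the same boundary are isotopic. So we may assume that $f(S_C^\pm)=S_{C'}^\pm$. The directions of the $x$-axes show that $f(B_C)=B_{C'}$. $\square$

## §5. The pattern theorem

In this section we show that a typical prime knot has linearly many marks, each confined to a part of its diagram of bounded size. We first divide the diagram.

**Lemma 5.1.** *Let $r$ be a positive integer, and let $G$ be a connected planar graph with $k\ge r$ vertices, all of degree at most $4$. Its vertices can be partitioned into connected sets, each with between $r$ and $4r$ elements, so that at most $Akr^{-1/3}$ edges join different sets.*

*Proof.* Put $\rho=r^{2/3}$. By Lipton and Tarjan [LT, Theorem 2], one can remove $O(k\rho^{-1/2})$ vertices so that every remaining component has at most $\rho$ vertices. Call these components and the removed vertices *clusters*. Choose a spanning tree of $G$ which contains a spanning tree of each cluster.

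A tree with degrees at most $4$ and more than $4r$ vertices has an edge with at least $r$ vertices on each side. So at most $k/r$ cuts divide our tree into subtrees of the required sizes. An edge of $G$ between two subtrees either joins different clusters or lies in a cluster that was cut. There are at most $Ak\rho^{-1/2}+2\rho k/r$ such edges. $\square$

Let $R$ be a large integer, to be fixed later, and put
$$r=\lceil(\log R)^{5/4}\rceil,\qquad b=r^{3/4}.$$
We will use that, as $R\to\infty$,
$$b=o(\log R)\qquad\text{and}\qquad \log R=o(r).\tag{5.1}$$

We ignore the finitely many knots with $c(K)<R$. For every other prime knot $K$, fix an orientation, a minimal diagram $D$ and an active crossing $c_0$. Partition the crossings by Lemma 5.1 with parameter $R$, and partition each of the resulting sets again with parameter $r$.

Thicken the subgraph spanned by each set to a connected subsurface of $S^2$, and fill in any boundary curve which misses $D$. The surfaces from the first partition are the *regions*, and those from the second are the *cells*. We take the regions to be disjoint, and the cells to be disjoint and in the interiors of the regions. If $K\in\mathcal P_n$, the boundaries of the regions meet $D$ in at most $AnR^{-1/3}$ points. The boundaries of the cells meet $D$ in at most $Anr^{-1/3}$ points.

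Let $\mathcal C_K$ be the family of boundary circles of the regions, and put $j_R(K)=j(K,\mathcal C_K)$. The spheres of $\mathcal C_K$ cut $S^3$ into punctured balls. One lies over each region, and the others lie over parts of $S^2$ without crossings. The latter contain no marks, by Lemma 2.1(1), since crossing changes turn $K$ into the unknot without affecting them. So the marks counted by $j_R(K)$ lie over regions.

A cell not containing $c_0$ has one boundary circle separating it from $c_0$, its *outer circle*. A *site* is an outer circle which is not idle and meets $D$ in at most $b$ points. Two sites are *equivalent* if they are alike and lie in the same region. Let $N(K)$ be the number of equivalence classes of sites.

**Lemma 5.2.** *There is a $\delta>0$, independent of $R$, such that if $R$ is large enough, then for all large $n$ at most $\mu^{n/2}$ knots $K\in\mathcal P_n$ have $N(K)\le\delta n/r$.*

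*Proof.* A prime knot is determined by its group up to mirror image [Wh], [GL]. We give a short code for the group of such a knot.

*The code.* Since $D$ is minimal, equivalent sites have the same number of crossings inside. If one outer circle lies inside another, it has strictly fewer crossings inside. In particular equivalent sites are not nested.

First, shrink the inside of each outermost idle outer circle to a point, which we call a *blank vertex*. By Lemma 4.1 no site is lost. Next, go through the classes of sites in decreasing order of the number of crossings inside. If a class still has members which have not disappeared, *keep* one of them. Shrink the inside of each of the others to a *pointer vertex*, which records the kept site and the rotation that identifies the two. Because of the order chosen, a kept site never disappears later.

The crossings which survive lie in cells of three kinds: those whose outer circle is kept, those whose outer circle has more than $b$ points, and the cell containing $c_0$. Their number is at most
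$$4rN(K)+4r\cdot\frac{Anr^{-1/3}}{b}+4r\ \le\ A\big(\delta n+nr^{-1/12}+r\big).$$

Draw what is left of $D$, together with the kept sites and the surviving members of $\mathcal C_K$. This is a connected planar map with at most $A(\delta n+nr^{-1/12}+r)$ edges. Label it, from a bounded alphabet, with the crossing information, the orientations, the kinds of vertices and curves, and the insides of the circles. By Tutte's enumeration [Tu], the number of labelled maps with at most $e$ edges is at most $A^e$.

There are at most $n/r$ pointer vertices. Each points to one of at most $4R/r$ kept sites in its own region, with one of at most $b$ rotations. The regions can be read from the map, since what survives of a region is connected. So the number of codes is at most
$$\exp\big(A(\delta n+nr^{-1/12}+r)\big)\cdot(4R)^{n/r}.$$
Choose $\delta$ with $A\delta<\frac14\log\mu$. By (5.1), twice this number is at most $\mu^{n/2}$ once $R$, and then $n$, is large.

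*The code determines the group.* Replace each pointer vertex by a copy of the inside of its kept site, and repeat. This terminates, because a pointer vertex inside a kept site stands for a site with fewer crossings inside. We obtain a diagram $D'$ with crossings and blank vertices only. Let $D''$ be obtained from $D'$ by filling each blank vertex with the part of $D$ from which it came.

Each substitution is realized by the restriction of a homeomorphism of the whole pair $(S^3,K)$, and such homeomorphisms carry trivial balls to trivial balls. By Lemma 4.1 and induction on the number of crossings inside a site, $D''$ is a diagram of $K$ in which the ball over each refilled disc lies in a trivial ball. So all Wirtinger generators in each such disc are equal.

The group of $K$ therefore has a presentation with one generator for each edge of $D'$. The relations are the Wirtinger relations at the crossings, and the equality of all generators at each blank vertex. This presentation depends only on the code. $\square$

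**Theorem 5.3.** *There are $R$ and $\varepsilon>0$ such that the knots $K\in\mathcal P_n$ with $j_R(K)<\varepsilon n$ form an exponentially small proportion of $\mathcal P_n$.*

*Proof.* Put $\varepsilon=R^{-1/4}$ and $m=\lfloor\varepsilon n\rfloor$. We take $R$ large, and then $n$ large. Let $\mathcal B_n$ be the set of $K\in\mathcal P_n$ with $j_R(K)<\varepsilon n$ and $N(K)>\delta n/r$. By Lemma 5.2 and Theorem 3.2, it suffices to show that
$$|\mathcal B_n|\le\mu^{n+o(n)}e^{-m}.$$

Let $K\in\mathcal B_n$, and let $\mathcal C'\subset\mathcal C_K$ be given by Lemma 4.2. Two sites in different regions are separated by a member of $\mathcal C_K$. That member has a site inside it, so by Lemma 4.1 it is not idle, and it belongs to $\mathcal C'$. In particular $\mathcal C'$ is nonempty, as one region contains at most $4R$ sites.

Fix a site in each class, and let $\mathcal S$ be any set of $m$ of these sites. The number of choices for $\mathcal S$ is at least
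$$\Big(\frac{\delta n}{rm}\Big)^m\ge R^{m/5}.$$
The web $\Gamma=\Gamma(\mathcal C'\cup\mathcal S)$ is prime by Lemma 4.2. Its number of vertices satisfies
$$m\le v\le mb+AnR^{-1/3}\le2mb.$$
Color its vertices according to whether they lie on $\mathcal C'$ or on $\mathcal S$. By Lemmas 3.1, 4.2 and 4.3, the knot $\hat\Gamma$ is prime, with
$$c(\hat\Gamma)\le n+Amb,\qquad j(\hat\Gamma)\le v+j_R(K)\le3mb.$$

We now count the pairs $(K,\mathcal S)$ that give the same knot. By Lemma 3.1, a knot with $j\le 3mb$ arises from at most $A^{mb}$ colored webs with at most $2mb$ vertices. A colored web determines $K$, as the closed curve running along its $x$-axes.

We claim that at most $v$ of the sets $\mathcal S$ give equivalent colored webs. Otherwise, fix a vertex $u$ on $\mathcal C'$, and map all these webs to one of them by equivalences. Two of these equivalences agree at $u$. So there are $\mathcal S_1\ne\mathcal S_2$ and a color-preserving equivalence
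$$f:\Gamma(\mathcal C'\cup\mathcal S_1)\to\Gamma(\mathcal C'\cup\mathcal S_2)$$
which is the identity on the vertex ball at $u$. Then $f$ preserves the orientation of $K$. It therefore preserves each of the arcs into which $\mathcal C'$ divides $K$.

For $C\in\mathcal S_1$, the sites $C$ and $f(C)\in\mathcal S_2$ meet a common such arc. So they are not separated by a member of $\mathcal C'$, and they lie in the same region. By Lemma 4.4 they are equivalent, and hence equal, since we fixed one site in each class. Thus $\mathcal S_1=\mathcal S_2$, a contradiction. This proves the claim.

Altogether,
$$|\mathcal B_n|\,R^{m/5}\le 2mb\,A^{mb}\,p_{n+Amb}.$$
By Theorem 3.2,
$$|\mathcal B_n|\le\mu^{n+o(n)}\big(A^bR^{-1/5}\big)^m.$$
The constant $A$ does not depend on $R$. So by (5.1) we have $A^bR^{-1/5}\le e^{-1}$ when $R$ is large. $\square$

**Corollary 5.4.** *Let $P$ be a prime tangle and $J$ a nontrivial knot. There is an $\varepsilon>0$ such that all but an exponentially small proportion of the knots $K\in\mathcal P_n$ have the following properties.*

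*(1) $K$ contains at least $\varepsilon n$ disjoint copies of $P$, bounded by incompressible Conway spheres.*

*(2) $K$ is a satellite knot with companion $J$.*

*(3) The genus, the bridge number and the unknotting number of $K$ are at least $\varepsilon n$.*

*In particular, hyperbolic knots are exponentially rare.*

*Proof.* (1) Apply Theorem 5.3 to $T(P)$, and use Lemma 2.2 and (a).

(2) Apply (1) to the tangle formed by two parallel strings tied in $J$. It is prime, because its double branched cover is the exterior of a composite knot. It contains an incompressible torus which bounds a copy of the exterior of $J$. This torus remains incompressible in the orbifold of $K$. So it is incompressible and not boundary parallel in the exterior of $K$.

(3) Apply (1) to $Q$, and let $\Sigma$ be the double branched cover of $K$. The complement in $\Sigma$ of the covers $\tilde Q_i$ of the copies of $Q$ is connected. So $H_1(\Sigma;\mathbb Z_3)$ maps onto $\bigoplus_iH_1(\tilde Q_i,\partial\tilde Q_i;\mathbb Z_3)$, and each summand is nonzero. The dimension of $H_1(\Sigma;\mathbb Z_3)$ is a lower bound for twice the genus, for the bridge number and for the unknotting number. $\square$

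## §6. Achirality of prime knots

In this section $T=T(P_0)$, where $P_0$ is given by Lemma 2.3. Then $T$ is not equivalent to its mirror image $T^*$. So every mark $x$ has a sign $w(x)=\pm1$, which is $+1$ exactly when $x$ is positive.

The strings of the marks in $\mathcal M(K)$ occur along $K$ in a cyclic order. A homeomorphism of $(S^3,K)$ preserving $\mathcal M(K)$ preserves or reverses this order. So it permutes the marks in one of at most $4|\mathcal M(K)|$ ways, which we call *dihedral*. The dihedral permutations depend only on the cyclic arrangement of the strings.

**Theorem 6.1.** *Symmetric knots are exponentially rare. That is, there is an $\eta>0$ such that for all large $n$, all but at most $e^{-\eta n}p_n$ of the prime knots with at most $n$ crossings are absolutely chiral and non-invertible.*

*Proof.* Fix $R$ and $\varepsilon$ as in Theorem 5.3. It suffices to bound the set $\mathcal A_n$ of symmetric knots $K\in\mathcal P_n$ with $j_R(K)\ge\varepsilon n$.

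There are only finitely many possibilities for the part of a diagram in a region. For each one that occurs, fix a largest family of disjoint positive marks in the punctured ball over it. If we replace some of these copies of $T$ by $T^*$, we get a new tangle in the punctured ball. By general position it has a diagram in the region, with the same endpoints. Only finitely many tangles arise in this way. So there is a constant $c$ such that each has a diagram with at most $c$ crossings.

Let $K\in\mathcal A_n$. The fixed families together form a set of at least $\varepsilon n$ marks, and we may assume that it is contained in $\mathcal M(K)$. Let $g$ be a homeomorphism of $(S^3,K)$ which reverses the orientation of $S^3$, or of $K$, or of both. Isotope it to preserve $\mathcal M(K)$. Let $\gamma$ be the permutation it induces on the marks, and let $\theta=\pm1$ be its degree on $S^3$. Then
$$w(\gamma x)=\theta\,w(x)\qquad\text{for all }x\in\mathcal M(K).\tag{6.1}$$

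By Lemma 2.3, $\gamma$ fixes no mark. So the graph joining each $x$ to $\gamma x$ is 3-colorable. Hence our set of marks has a subset $I$ with $|I|\ge\varepsilon n/3$ and $I\cap\gamma I=\emptyset$.

Let $\kappa>0$ be small, and put $m=\lfloor\kappa n\rfloor$. For a set $S\subset I$ of $m$ marks, let $K_S$ be the knot obtained by replacing each of them by $T^*$. It is prime by (a), and $c(K_S)\le n+cm$.

The balls of $\mathcal M(K)$ are disjoint marks of $K_S$, so we may assume that they belong to $\mathcal M(K_S)$. There is no further member, for it would be a further disjoint mark of $K$. The cyclic arrangement of the strings is unchanged, since $T$ and $T^*$ join their endpoints in the same way. Only the signs on $S$ have changed. Writing $w'$ for the new signs, we get from (6.1) that
$$\{x: w'(\gamma x)\ne\theta\,w'(x)\}=S\cup\gamma^{-1}S.\tag{6.2}$$

We now count the pairs $(K,S)$ for which $K_S$ is a given knot $K'$. Put $M=|\mathcal M(K')|$, so that $M\le A(n+cm)$.

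- There are at most $8M$ choices of the dihedral permutation $\gamma$ and the sign $\theta$.
- These determine the set (6.2), which has $2m$ elements. So there are at most $4^m$ choices for the members of $\mathcal M(K')$ that were changed.
- By Lemma 2.1(3), there are at most $A^m$ ways to change them back.

These choices determine $K$, and they determine $S$ up to a dihedral permutation. So the number of pairs is at most $32M^2A^m$.

Each $K\in\mathcal A_n$ has at least $(\varepsilon n/3m)^m$ choices of $S$. Hence
$$|\mathcal A_n|\Big(\frac{\varepsilon}{3\kappa}\Big)^m\le 32A^2(n+cm)^2A^m\,p_{n+cm},$$
and by Theorem 3.2,
$$|\mathcal A_n|\le\mu^{n+o(n)}\Big(\frac{3A\mu^c\kappa}{\varepsilon}\Big)^m.$$
Choose $\kappa$ so that the fraction is at most $1/2$. Since $p_n=\mu^{n+o(n)}$, the theorem follows. $\square$

*Remark.* The constants produced by the proof are extremely small. So there is no conflict between Corollary 5.4 and the knot tables, in which nearly every knot is hyperbolic.

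*Remark.* Theorem 6.1 concerns all prime knots with at most $n$ crossings. It does not give the corresponding statement for knots with exactly $n$ crossings, or within the exponentially rare class of hyperbolic knots. Nor does it cover composite knots or links. For composite knots, [JLWW, Theorem 3.4] reduces achirality to a condition on the prime summands. However, a symmetry may then permute equal summands arbitrarily, and so need not act dihedrally on the marks.
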